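\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,mathrsfs}
\usepackage{a4wide}

\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MSpin}{\mathsf{MSpin}}
\newcommand{\LL}{\mathscr{L}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Positive Ricci curvature, mapping degrees and equivariant loop space homology}
\vskip 8mm
{\bf Abstract}
\end{center}
{\small We show that every closed simply connected manifold receives a map of nonzero degree from a closed manifold of positive Ricci curvature. More precisely, a spin bordism class of a simply connected space has a Ricci positive multiple if and only if its $\hat A$-genus vanishes. The proof combines the localization of the equivariant cohomology of the loop space with a Taub-NUT construction along submanifolds of codimension three. It is also shown that a closed simply connected manifold $M$ receives only finitely many degrees from each closed manifold if and only if the Chen integral of its volume form is exact on $LM$. We construct such manifolds in all large dimensions. Thus finite functorial semi-norms need not vanish on simply connected spaces, which answers a question of Gromov.}

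\vskip 8mm

Let $M$ be a closed oriented $n$-manifold and let $LM$ be its loop space, with the rotation action of the circle $\IT$. Given a closed $n$-form $\omega$ on $M$, integration along the evaluation map $\IT\times LM\to M$ produces a closed $(n-1)$-form $P\omega$ on $LM$. In the notation of Cacciatori and G\"uneysu \cite{cg}, this is the Chen integral $\rho\langle 1\otimes\omega\rangle$. It measures the volume swept out by loops: for a closed oriented $(n-1)$-manifold $N\to LM$ with adjoint map $f:\IT\times N\to M$ one has
\begin{align}\label{sweep}
\int_N P\omega=\pm\deg(f)\int_M\omega .
\end{align}

The equivariant cohomology of $LM$ obeys two different localization theorems. If one admits infinite sums of forms, as in \cite{cg}, it localizes to the constant loops \cite{jp}. This is the setting in which the supersymmetric path integral computes twisted indices and spectral flows \cite{cg,gl}. If one admits only finite sums and $M$ is simply connected, it localizes to a point, by a theorem of Goodwillie \cite{good}. It follows that the equivariant refinement of $P\omega$ is never exact for a volume form $\omega$, although $P\omega$ itself may be. The aim of this paper is to show that each of these two facts settles a geometric question about simply connected manifolds.

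We say that $N$ \emph{dominates} $M$ if there is a map $N\to M$ of nonzero degree. For a space $X$, the characteristic numbers of a closed spin manifold $f:M\to X$ are the integrals of products of Pontryagin classes with classes pulled back from $X$. They include the twisted indices and spectral flows of Dirac operators whose twisting data come from $X$. By the theorem of Lichnerowicz, the untwisted index $\hat A(M)$ obstructs positive Ricci curvature. Our first main result, Theorem \ref{main} below, says that for simply connected $X$ no other characteristic number does:
\begin{itemize}
\item[i)] \emph{If $X$ is simply connected and $n\geq 2$, then a class in $\MSpin_n(X)$ has a positive multiple represented by a simply connected manifold with $\Ric>0$ if and only if its $\hat A$-genus is zero.}
\item[ii)] \emph{A closed connected oriented manifold of dimension $\geq 2$ is dominated by a closed manifold with $\Ric>0$ if and only if its fundamental group is finite.}
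\end{itemize}
For positive scalar curvature, i) follows from the surgery theorem of Gromov and Lawson \cite{grl}. No such theorem is known for Ricci curvature. When $X$ is a point, Ricci positive generators of the rational kernel of $\hat A$ were found by G.~and P.~H\"ohn \cite{hh}, and Reiser \cite{reiser} treated oriented bordism modulo torsion. These results use explicit manifolds. The difficulty in i) and ii) is that the rational homotopy type of the target is arbitrary. We have no control over the degree, and we do not decide which simply connected manifolds themselves carry Ricci positive metrics.

Our second main result, Theorem \ref{main2}, shows how rigid the target can be. Following Crowley and L\"oh \cite{cl}, call $M$ \emph{strongly inflexible} if for every closed connected oriented $n$-manifold $N$ the set of degrees of maps $N\to M$ is finite. Hyperbolic manifolds have this property because of their simplicial volume. Gromov \cite[5.35]{gromov} asked whether every functorial semi-norm on homology vanishes on simply connected spaces. Crowley and L\"oh gave counterexamples which take the value $\infty$, and tied the case of finite semi-norms to the existence of a simply connected strongly inflexible manifold. To our knowledge this existence problem has remained open. Simply connected manifolds without self-maps of large degree go back to Arkowitz and Lupton \cite{al}, but Costoya, Mu\~noz and Viruel \cite{cmv} showed that nearly all known examples fail to be strongly inflexible. We prove:
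\begin{itemize}
\item[iii)] \emph{A closed simply connected manifold is strongly inflexible if and only if $P\omega$ is exact for a volume form $\omega$.}
\item[iv)] \emph{Simply connected strongly inflexible manifolds exist in all large dimensions. They can be chosen with $\Ric>0$, or with any prescribed connectivity.}
\end{itemize}

The proof of i) is an induction on the dimension. We represent a class in $X$ by a family of circles, whose base maps to a modification of the equivariant loop space of $X$. The circles are allowed to shrink to points in codimension three. This keeps the base simply connected, and it supplies positive Ricci curvature in the direction of the circles.

The metric construction has predecessors in the theory of principal bundles \cite{gpt} and, in dimension four, in the Gibbons-Hawking constructions of Foscolo \cite{foscolo} and of Bru\`e, Naber and Semola \cite{bns}. The exactness of $P\omega$ for a nonzero class $\omega$ is a failure of the BV exactness studied by Kuribayashi, Naito, Wakatsuki and Yamaguchi \cite{knwy}, who found an example of such a failure by computer. Our examples in iv) are derived critical loci, in analogy with the classical fact that a function need not lie in its Jacobian ideal.

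\section{Equivariant cohomology of the loop space}\label{loops}

In the sequel, homology and cohomology have rational coefficients, and $\IT=\IR/2\pi\mathbb Z$. We use \cite{fht} for rational homotopy theory. Let $X$ be a simply connected space of finite rational type with minimal model $(\Lambda V,d)$, and let $LX$ be its space of continuous loops. Let $\bar V$ be a copy of $V$ with degrees lowered by one. Define a derivation $s$ of $\Lambda V\otimes\Lambda\bar V$ by $sv=\bar v$, $s\bar v=0$, and extend $d$ by $ds+sd=0$. We recall from \cite{vb} that
\begin{itemize}
\item $(\Lambda V\otimes\Lambda\bar V,d)$ is a model of $LX$, and $P:H^n(X)\to H^{n-1}(LX)$ is induced by $s$;
\item $(\Lambda V\otimes \Lambda\bar V\otimes\IQ[t],\,D=d+ts)$ is a model of the Borel construction $LX\times_\IT E\IT$, where $t$ is the Chern class of the circle bundle $LX\times E\IT$ over it.
\end{itemize}

Assume for the rest of this section that $X$ is a finite complex with a base point, and let $h=(h_1,\dots,h_b)$ be a basis of $V^2=H^2(X)$. The fundamental group of $LX$ is $J:=\pi_2(X)$. As the $\IT$-action has fixed points, it lifts to the universal cover $\widetilde{LX}$. We set
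$$
\LL:=\widetilde{LX}\times_\IT E\IT .
$$
This space is simply connected. The constant loops lift to copies of $X$ in $\widetilde{LX}$ which are indexed by $j\in J$ and fixed by $\IT$. They give maps
$$
c_j:X\times B\IT\longrightarrow\LL .
$$
The following is a relative form of Goodwillie's theorem.

\begin{Lemma}\label{good} The pullbacks of the $h_i$ to $\widetilde{LX}$ under evaluation at $0$ extend to classes $h_i\in H^2(\LL)$ with the following properties.\\
a) One has $H^*(\LL)[t^{-1}]=\IQ[h_1,\dots,h_b,t,t^{-1}]$.\\
b) One has $c_j^*h_i=h_i+\ell_i(j)t$, where the vectors $\ell(j)\in\IQ^b$, $j\in J$, form a translate of a lattice of rank $b$.
\end{Lemma}

\begin{proof} a) The Borel construction of $LX$ is nilpotent, and $\LL$ is its universal cover. Hence a model $C$ of $\LL$ is obtained from the above model by dividing out the generators $\bar h_i$ of degree one. In $C$ we have $Dh_i=0$. For a generator $v$ of degree $\geq3$ we have $\bar v=t^{-1}(Dv-dv)$ with $dv\in\Lambda V$. So $C[t^{-1}]$ is freely generated over $\IQ[h,t,t^{-1}]$ by the pairs $v,Dv$, and these generate a contractible algebra.\\
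b) The class $c_j^*h_i$ restricts to $h_i$ on $X$, so it has the stated form. Let $u:S^2\to X$ represent $j$ and let $\IT$ rotate $S^2$. Sending a point to the image under $u$ of its orbit is an equivariant map $S^2\to LX$. A lift to $\widetilde{LX}$ takes the two poles into the copies $0$ and $j$ of $X$. The localization formula on $S^2$ gives $\ell_i(j)-\ell_i(0)=\pm\langle h_i,j\rangle$.
\end{proof}

\section{Circle fibrations and positive Ricci curvature}\label{ricci}

Let $E$ be a Hermitian vector bundle of rank two, and let $\nu:=\mathfrak{su}(E)$, a Euclidean bundle of rank three. The Hopf map $\mu:E\to\nu$, normalized by $|\mu(v)|=|v|^2$, identifies $E/\IT$ with $\nu$.

\begin{Definition} A \emph{circle fibration} is the orbit map $\pi:M\to N$ of a smooth $\IT$-action which is free outside a fixed submanifold $Z$ of codimension four. The normal bundle of $Z$ is then a bundle $E$ as above, on which $\IT$ acts by scalars. We give $N$ the smooth structure in which $\pi$ equals $\mu$ on an invariant tubular neighbourhood of $Z$.
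\end{Definition}

Thus $Z$ has codimension three in $N$. On $M\setminus Z$ one has $TM\cong\pi^*TN\oplus\IR$, so an orientation or a spin structure on $N$ induces one on $M$. If $N$ is simply connected and $Z\neq\emptyset$, then $M$ is simply connected, since a free orbit is contractible in a normal $3$-sphere of $Z$.

\begin{Theorem}\label{lift} Let $\pi:M\to N$ be a circle fibration of closed connected manifolds with $Z\neq\emptyset$. If $N$ has a metric with $\Ric>0$, then so has $M$.
\end{Theorem}

Let $n=\dim M\geq4$ and $a:=1/(2n)$. We use the sign convention $\Delta=\mathrm{tr}\,\nabla^2$. Fix a unitary connection on $E$. On the tubular neighbourhood write
$$
y=\mu(v),\qquad r=|y|,\qquad k=|\nabla y|^2,\qquad \theta=\mathrm{Im}\langle\nabla v,v\rangle/|v|^2,
$$
and extend $\theta$ to a connection form on $M\setminus Z$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. The following estimate will be used twice.

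\begin{Lemma}\label{conf} For every $C$ there is $\varrho_0>0$ with the following property. Let $\gamma$ be a Riemannian metric in dimension $3\leq m\leq n$, and let $0<\varrho\leq\varrho_0$ and $w$ be functions with
\begin{align}\label{hyp}
|d\varrho|\leq 1+C\varrho,\quad \nabla^2\varrho\geq-C\gamma,\quad\Delta\varrho\geq \frac2\varrho-C,\quad |dw|\leq C,\quad|\nabla^2w|\leq \frac C\varrho .
\end{align}
Then for $\psi=\varrho^{1-a}+w$ and $0<\kappa\leq1$ one has
$$
\Ric(e^{-2\kappa\psi}\gamma)\geq\Ric(\gamma)+\kappa\varrho^{-1-a}\gamma .
$$
\end{Lemma}

\begin{proof} The conformal transformation law gives
$$
\Ric(e^{-2\kappa\psi}\gamma)\geq\Ric(\gamma)+\kappa(m-2)\nabla^2\psi+\kappa\big(\Delta\psi-(m-2)|d\psi|^2\big)\gamma .
$$
Up to errors $o(\varrho^{-1-a})$ as $\varrho\to0$, we have
$$
\nabla^2\psi\geq-(1-a)a\varrho^{-1-a}\gamma,\qquad\Delta\psi\geq(1-a)(2-a)\varrho^{-1-a},\qquad |d\psi|^2=0 .
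$$
Finally, $(1-a)(2-(m-1)a)\geq\frac78\cdot\frac32>1$.
\end{proof}

\begin{Lemma}\label{adapt} If $N$ has a metric with $\Ric>0$, then it has one of the form $g=g_Z+k+O(r^2)$ near $Z$, where $g_Z$ is pulled back from $Z$.
\end{Lemma}

\begin{proof} Let $g$ be Ricci positive and put $g_0=g_Z+k$ with $g_Z=g|_Z$. By the uniqueness of tubular neighbourhoods we may assume, after a diffeomorphism, that $g=g_0+O(r)$. The metrics
$$
g_\delta=g+\chi(r/\delta)(g_0-g)
$$
are bounded in $C^1$ as $\delta\to0$. They agree with $g$ for $r\geq\delta$ and have Ricci curvature $O(1/\delta)$ for $r\leq\delta$. Put $\varrho=\sqrt{r^2+\delta^2}$. With respect to $g_\delta$ we have $\nabla^2r^2=2k+O(r)$, hence
$$
\nabla^2\varrho=\varrho^{-1}(k-d\varrho^2)+O(1).
$$
As $d\varrho^2\leq k$, the conditions (\ref{hyp}) hold uniformly in $\delta$ for $w=-\delta^{1-a}$. Fix a small $r_0$ and consider
$$
e^{-2\kappa\psi}g_\delta,\qquad\psi=\chi(r/r_0)(\varrho^{1-a}-\delta^{1-a}).
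$$
Choose $\kappa>0$ so small that this metric is Ricci positive on $\{r\geq r_0/2\}$ for all small $\delta$. By Lemma \ref{conf} it is Ricci positive on $\{\delta\leq r\leq r_0/2\}$. On $\{r\leq\delta\}$ its Ricci curvature is at least $\kappa(2\delta)^{-1-a}-O(1/\delta)$, which is positive for small $\delta$. The metric equals $g_0+O(r^2)$ near $Z$.
\end{proof}

Fix $g$ as in Lemma \ref{adapt} and a small $r_0$. For $\epsilon>0$ we set
$$
G:=\frac{\chi(r/r_0)}{2r},\qquad \gamma_\epsilon:=\pi^*(g+\epsilon Gk)+\frac{\epsilon^2}{1+\epsilon G}\,\theta^2,\qquad\varrho:=r+\frac\epsilon2 .
$$
Since $|\nabla v|^2=k/(4r)+r\theta^2$, we have near $Z$
\begin{align}\label{smooth}
\gamma_\epsilon=\pi^*g+2\epsilon|\nabla v|^2-\frac{2\epsilon}{\varrho}(r\theta)^2 .
\end{align}
So $\gamma_\epsilon$ is a smooth metric on $M$. Its model in the normal directions is the Taub-NUT metric on $\IC^2$,
$$
\mathsf{TN}_\epsilon=U|dy|^2+\epsilon^2U^{-1}\theta^2,\qquad U=1+\frac{\epsilon}{2r},
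$$
which is Ricci flat \cite{hawking}. For this metric one has $|dr|\leq1$ and $\Delta r=2/\varrho$. Moreover $r$ is convex, because $Ur^2$, $U^{-1}$ and $|dr|=U^{-1/2}$ all increase with $r$.

\begin{Lemma}\label{near} Let $w\in C^\infty(N)$. There is $C$ such that on a fixed neighbourhood of $Z$, for all small $\epsilon$ and with respect to $\gamma_\epsilon$, the conditions (\ref{hyp}) hold and
$$
|\Ric(\gamma_\epsilon)-\pi^*\Ric(g)|\leq C\epsilon/\varrho .
$$
\end{Lemma}

\begin{proof} Around a point of $Z$ choose normal coordinates $z$ and a radially parallel unitary frame of $E$. The connection form of $E$ is then $O(|z|)$. All estimates below are uniform in these choices, which form a compact family.

First consider a point with $z=0$ and $r=\lambda\geq\epsilon$. Near it write $\theta=d\phi+\eta+O(|z|)dz$, where $\phi$ is a fibre coordinate and $\eta$ is a $1$-form in $y$ which is invariant under dilations. Substitute
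$$
z=\lambda z',\qquad y=\lambda y',\qquad\phi=\lambda\phi'/\epsilon,\qquad\sigma=\epsilon/\lambda .
$$
Then $\epsilon\theta/\lambda=d\phi'+\sigma\eta+\sigma\,O(\lambda^2)$ and $\epsilon G=\sigma/(2|y'|)$. On a fixed ball in the new coordinates, $\lambda^{-2}\gamma_\epsilon$ is therefore a family of metrics which is smooth in $(\lambda,\sigma)\in[0,\lambda_0]\times[0,1]$. It has two properties:
\begin{itemize}
\item it equals $|dz'|^2+\mathsf{TN}_\sigma+O(\lambda^2)$, with all derivatives;
\item for $\sigma=0$ it is the product of $\lambda^{-2}g$ with a line.
\end{itemize}
Hence the components of $\Ric(\gamma_\epsilon)-\pi^*\Ric(g)$ in these coordinates are smooth in $(\lambda,\sigma)$, vanish to second order at $\lambda=0$, and vanish at $\sigma=0$. So they are $O(\sigma\lambda^2)$. The norm of this tensor with respect to $\gamma_\epsilon$ is thus $O(\sigma)=O(\epsilon/\varrho)$.

For $r\leq\epsilon$ substitute $z=\epsilon z'$ and $v=\sqrt\epsilon\,v'$. By (\ref{smooth}),
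$$
\epsilon^{-2}\gamma_\epsilon=|dz'|^2+\mathsf{TN}_1+O(\epsilon^2)
$$
on a fixed ball, with all derivatives. So the Ricci curvature of $\gamma_\epsilon$ is bounded there, and $\epsilon/\varrho\geq2/3$.

In both regions the rescaled metric differs from its model by $O(\varrho^2)$. The first three conditions in (\ref{hyp}) therefore follow from the properties of $r$ on Taub-NUT space. The first two derivatives of $w$ in the rescaled coordinates are $O(\varrho)$, which gives the last two conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}] Consider on $N\setminus Z$ the function
$$
W_0=G/2+\chi(r/r_0)r^{1-a}.
$$
The function $1/r$ is harmonic for $g_Z+k$, so $\Delta(1/r)=O(1/r)$ for $g$. Also $\Delta r^{1-a}$ is asymptotic to $(1-a)(2-a)r^{-1-a}$. Thus $\Delta W_0$ is integrable and tends to $+\infty$ at $Z$. By the divergence theorem,
$$
\int_{N\setminus Z}\Delta W_0=\pi\,\mathrm{vol}(Z)>0 .
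$$
Hence there is $u\in C^\infty(N)$ of mean zero with $u<\Delta W_0$. Solve $\Delta w=-u$ on $N$. Then $W:=W_0+w$ satisfies $\Delta W>0$ on $N\setminus Z$. We claim that
$$
g_\epsilon:=e^{-2\epsilon\psi}\gamma_\epsilon,\qquad\psi:=\chi(r/r_0)\varrho^{1-a}+w,
$$
is Ricci positive for small $\epsilon$.

By Lemmas \ref{conf} and \ref{near} there is $r_1>0$ such that for $r\leq r_1$ and all small $\epsilon$,
$$
\Ric(g_\epsilon)\geq\pi^*\Ric(g)+\epsilon\big(\varrho^{-1-a}-C\varrho^{-1}\big)\gamma_\epsilon>0 .
$$
On the compact complement of $\{r<r_1\}$ we have $g_\epsilon=\pi^*g'+f^2\theta^2$ with
$$
g'=g+O(\epsilon),\qquad\log f=\log\epsilon-\epsilon W+O(\epsilon^2),
$$
both in $C^2$. Let $F=d\theta$, let $e$ be a vertical unit vector and let $\xi$ be horizontal. The submersion formulae \cite[Ch.~9]{besse} read, with all operators taken with respect to $g'$,
\begin{align*}
\Ric(g_\epsilon)(\xi,\xi)&=\Ric(g')(\xi,\xi)-f^{-1}\nabla^2f(\xi,\xi)-\tfrac12f^2|\iota_\xi F|^2,\\
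\Ric(g_\epsilon)(e,\xi)&=\pm\tfrac12f^{-2}\,\mathrm{div}(f^3F)(\xi),\\
\Ric(g_\epsilon)(e,e)&=-f^{-1}\Delta f+\tfrac14f^2F_{ij}F^{ij}.
\end{align*}
So the Ricci tensor has the block form
$$
\begin{pmatrix}\Ric(g)+O(\epsilon)&O(\epsilon)\\ O(\epsilon)&\epsilon\Delta W+O(\epsilon^2)\end{pmatrix},
$$
which is positive definite for small $\epsilon$.
\end{proof}

\section{The transfer map}\label{transfer}

Let $X$ be a finite simply connected complex. We now take $E\to BU(2)$ to be the universal bundle, and write $D(\cdot)$ and $S(\cdot)$ for disc and sphere bundles. The space $S(\nu)=S(E)/\IT$ is a model of $B\IT^2$, so that
$$
H^*(X\times S(\nu))=H^*(X)[x,y].
$$
Here $x$ is the Chern class of $S(E)\to S(\nu)$, and the image of $H^*(X\times D(\nu))$ consists of the polynomials which are symmetric in $x,y$.

Choose an equivariant map $S(E)\to E\IT$. Together with the $j$-th copy of the constant loops it gives an equivariant map $X\times S(E)\to\widetilde{LX}\times E\IT$. We denote the quotient map $X\times S(\nu)\to\LL$ by $c_j$ again, so that $c_j^*t=x$. Attaching along these maps, we define
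$$
Y:=(\widetilde{LX}\times E\IT)\cup\bigsqcup_{j\in J}X\times D(E),\qquad X':=Y/\IT=\LL\cup\bigsqcup_{j\in J}X\times D(\nu).
$$
The space $X'$ is simply connected by van Kampen's theorem. Evaluation at $0$ and the projections to $X$ define a map $Y\to X$, which is not $\IT$-invariant.

Let $N$ be a closed manifold with a map to $X'$. By transversality we can deform the map so that the preimage of the $j$-th zero section is a submanifold $Z_j$, a tubular neighbourhood of $Z_j$ goes to $X\times D(\nu)$ by a bundle map, and the closure $N^\circ$ of the complement of these neighbourhoods goes to $\LL$. Only finitely many $Z_j$ are nonempty. The pullback of $Y\to X'$ is then a circle fibration $M\to N$ with fixed set $Z=\bigsqcup Z_j$, and $M$ maps to $X$. The same construction applies to bordisms and defines the \emph{transfer}
$$
\tau:\MSpin_{n-1}(X')\longrightarrow\MSpin_n(X),\qquad[N\to X']\longmapsto[M\to X],
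$$
and likewise in oriented bordism.

We write $\mathsf M_*(X)$ for rational spin bordism, which agrees with rational oriented bordism, and $\mathsf M_*:=\mathsf M_*(\mathrm{pt})$. We recall that $\mathsf M_*(X)$ is a free $\mathsf M_*$-module on any set of homogeneous lifts of a basis of $H_*(X)$, and that $H_*(X)$ is spanned by stably framed manifolds. As $\tau$ is $\mathsf M_*$-linear, it induces a map $\bar\tau:H_{n-1}(X')\to H_n(X)$.

Let $\partial_jN\to X\times S(\nu)$ be the boundary of the tubular neighbourhood of $Z_j$. The family $([\partial_jN])_j$ is the image of $[N]$ under the Mayer-Vietoris boundary map of $X'$. Exactness of the Mayer-Vietoris sequence in cohomology therefore gives:

\begin{Lemma}\label{mv} Let $\phi_j\in H^{n-2}(X\times S(\nu))$, $j\in J$, satisfy $\sum_j\langle\phi_j,[\partial_jN]\rangle=0$ for all stably framed $N\to X'$ of dimension $n-1$. Then there is $\phi\in H^{n-2}(\LL)$ such that every $\phi_j-c_j^*\phi$ is symmetric in $x,y$.
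\end{Lemma}

\begin{Proposition}\label{onto} The map $\bar\tau:H_{n-1}(X')\to H_n(X)$ is surjective for $n\geq3$.
\end{Proposition}

\begin{proof} Let $\omega\in H^n(X)$ vanish on the image of $\bar\tau$. We have to show that $\omega=0$.

i) Taking manifolds $N\to\LL$, we see that the pullback of $\omega$ to the circle bundle $\widetilde{LX}\times E\IT\to\LL$ has fibre integral zero. By the Gysin sequence it is the pullback of a class $q\in H^n(\LL)$. We claim that
\begin{align}\label{residue}
c_j^*q=\omega+x\phi_j\qquad\text{and}\qquad\langle\omega,\bar\tau[N]\rangle=\pm\sum_j\langle\phi_j,[\partial_jN]\rangle
\end{align}
for certain classes $\phi_j$ and all $N\to X'$, with a universal sign.

To see this, let $\hat Y$ be obtained from $Y$ by replacing each $D(E)$ with the disc bundle of the tautological line bundle over $S(\nu)$. The blow-down gives a map $\hat Y\to Y\to X$. The orbit map and the bundle projections give a map $\hat Y\to\LL$. The class $q-\omega\in H^n(\hat Y)$ vanishes on $\widetilde{LX}\times E\IT$. So it is the image of a relative class, given on the $j$-th disc bundle by the Thom class times some $\phi_j$. Restriction to the zero section gives the first formula.

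The corresponding blow-up $\hat M\to M$ has degree one, and $\hat M$ maps to $\hat Y$. The composition $\hat M\to\LL$ factors through the $(n-1)$-manifold $N^\circ$, so $q$ vanishes on $[\hat M]$. Evaluating $q-\omega$ on $[\hat M]$ gives the second formula.

ii) By (\ref{residue}) and Lemma \ref{mv} we can replace $q$ with $q-t\phi$ and assume that every $\phi_j$ is symmetric. By Lemma \ref{good} a), the image of $q$ in $H^*(\LL)[t^{-1}]$ is a homogeneous polynomial $Q(h,t)$, with negative powers of $t$ allowed. By Lemma \ref{good} b), the symmetry of $\phi_j$ says that
\begin{align}\label{symm}
\frac{Q(h+\ell x,x)-\omega}{x}=\frac{Q(h+\ell y,y)-\omega}{y}\qquad\text{in }H^*(X)[x^{\pm1},y^{\pm1}]
\end{align}
for $\ell=\ell(j)$. Both sides are polynomials in $\ell$, and the $\ell(j)$ are Zariski dense. Hence (\ref{symm}) is an identity of polynomials in $\ell$.

iii) If $n$ is odd, then $Q=0$, and (\ref{symm}) gives $\omega=0$. If $n=2m$, write $Q=\sum_iQ_i(h)t^{m-i}$ with $Q_i$ homogeneous of polynomial degree $i$. We substitute $\ell=-h/x$ in (\ref{symm}) and take the component in $H^n(X)[x^{\pm1},y^{\pm1}]$. The result is
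$$
\omega\,(1-y/x)=Q_m(h)\,(1-y/x)^m .
$$
As $m\geq2$, this forces $\omega=0$.
\end{proof}

\begin{Proposition}\label{image} For $n\geq3$, the image of $\tau:\mathsf M_{n-1}(X')\to\mathsf M_n(X)$ is the kernel of $\hat A$.
\end{Proposition}

\begin{proof} The image lies in the kernel by the theorem of Atiyah and Hirzebruch \cite{ah} that $\hat A$ vanishes on a closed connected spin manifold with a nontrivial circle action.

Let $I\subset\mathsf M_*$ be the kernel of $\hat A$ and let $K$ be the class of a K3 surface, so that $\mathsf M_*=\IQ[K]\oplus I$. By Proposition \ref{onto}, $\mathsf M_*(X)$ is generated as a module by the class of a point, by maps $S^2\to X$, and by elements of the image of $\tau$. It therefore suffices to show that the image contains $I\cdot\mathsf M_*(X)$ and the classes $K\cdot[S^2\to X]$. Indeed, in degree $n\geq3$ the cokernel is then spanned by a power of $K$, on which $\hat A$ is nonzero.

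i) By Stolz \cite{stolz}, $I$ is spanned by total spaces of $\mathbb HP^2$-bundles with structure group $PSp(3)$ over closed spin manifolds. A maximal torus $T$ induces a surjection $\mathsf M_*(BT)\to\mathsf M_*(BPSp(3))$, so we may take the structure group to be the diagonal torus. This torus commutes with the circle $\{\mathrm{diag}(z,z,z)\}/\pm1$, which acts on $\mathbb HP^2$ freely outside its fixed set $\IC P^2$. So $I$ is spanned by total spaces of circle fibrations $M\to N$.

Any circle fibration is pulled back from the space $\mathrm{pt}'$: one classifies $E$ over $Z$, and extends the resulting classifying map of the circle bundle over $N^\circ$. The constant loops with $j=0$ give a map $X\times\mathrm{pt}'\to X'$. For any $B\to X$, the transfer of $B\times N\to X'$ is then $B\times M\to X$.

ii) By naturality we may assume $X=S^2$. Let $h$ generate $H^2(S^2)$. The group $\mathsf M_6(S^2)$ is spanned by $K\cdot[S^2]$ and is detected by $\langle hp_1,[M]\rangle$. For a circle fibration, $TM-\pi^*TN$ is stably trivialized outside $Z$, so its first Pontryagin class is a multiple of the Thom class of $Z$. In the universal case its restriction to the zero section is $p_1(E)-p_1(\nu)=2c_2(E)$, so the multiple is $2$. For stably framed $N$ we obtain, with universal signs,
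$$
\langle hp_1,[M]\rangle=\pm2\sum_j\langle h,[Z_j]\rangle=\pm2\sum_j\langle hx,[\partial_jN]\rangle .
$$
Suppose that this always vanishes. By Lemma \ref{mv} there is $\phi\in H^4(\LL)$ such that all $c_j^*\phi-hx$ are symmetric. These classes do not involve $y$, so they lie in $H^4(S^2)=0$. If $Q(h,t)$ is the localization of $\phi$, we get $Q(h+\ell x,x)=hx$ for all $\ell$. Setting $h=0$ gives $Q=0$, a contradiction.
\end{proof}

\section{Construction of Ricci positive cycles}

\begin{Theorem}\label{main} Let $n\geq2$.\\
a) Let $X$ be a simply connected CW complex and $\alpha\in\MSpin_n(X)$. A positive multiple of $\alpha$ is represented by a closed simply connected manifold with $\Ric>0$ if and only if $\hat A(\alpha)=0$. In particular, every class in $H_n(X)$ has a positive multiple represented by such a manifold.\\
b) A closed connected oriented $n$-manifold is dominated by a closed manifold with $\Ric>0$ if and only if its fundamental group is finite.
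\end{Theorem}

\begin{proof} a) The condition is necessary by the theorem of Lichnerowicz. We prove sufficiency by induction on $n$, for all $X$ at once. For $n=2,3$ we have $\mathsf M_n(X)=H_n(X)$, and the Hurewicz map is onto. So a multiple of $\alpha$ is represented by a sphere.

Let $n\geq4$. The class $\alpha$ comes from a finite subcomplex of $X$, whose fundamental group can be killed by finitely many $2$-cells mapping to $X$. We may thus assume that $X$ is finite. By Proposition \ref{image} there is $\beta\in\MSpin_{n-1}(X')$ such that $\tau\beta$ is a positive multiple of $\alpha$.

Let $\beta_0$ be the same manifold as $\beta$, with a constant map to $\LL$ given by a constant loop. Then $\tau\beta_0$ is a product with a circle, mapped to a point of $X$, so $2\tau\beta_0=0$. Replacing $\beta$ with $2(\beta-\beta_0)$, we may assume that $\hat A(\beta)=0$.

As $X'$ is simply connected and has the homotopy type of a CW complex, the induction hypothesis applies. So a positive multiple of $\beta$ is represented by a map $N\to X'$ with $N$ closed, simply connected and Ricci positive. We can arrange that $Z\neq\emptyset$: since $\dim N\geq3$, a homotopy supported in a small ball pushes the map transversally across a zero section. The total space $M$ of the resulting circle fibration is simply connected, and it is Ricci positive by Theorem \ref{lift}. It represents a positive multiple of $\alpha$.

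The last assertion follows since every rational homology class has a multiple represented by a stably framed manifold, whose $\hat A$-genus is zero.\\
b) If the fundamental group is finite, apply a) to the fundamental class of the universal cover. Conversely, the image of the fundamental group under a map of nonzero degree between closed connected manifolds has finite index. The claim thus follows from the theorem of Bonnet and Myers.
\end{proof}

\section{Construction of strongly inflexible manifolds}

The manifolds of the previous section are twisted families of circles. We now show that products $\IT\times N$ would not have sufficed.

\begin{Proposition}\label{rigid} Let $M$ be a closed simply connected oriented manifold of dimension $n\geq2$, and let $\omega$ generate $H^n(M)$. The following are equivalent:
\begin{itemize}
\item[i)] $M$ is strongly inflexible;
\item[ii)] $M$ is not dominated by any product $\IT\times N$;
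\item[iii)] $P\omega=0$ in $H^{n-1}(LM)$.
\end{itemize}
\end{Proposition}

\begin{proof} A product $\IT\times N$ has self-maps of every degree, so i) implies ii). As $H_{n-1}(LM)$ is spanned by closed oriented manifolds, ii) implies iii) by (\ref{sweep}).

Assume iii), and let $N$ be a closed connected oriented $n$-manifold. Every map $N\to M$ factors up to homotopy through the quotient of $N$ by the $1$-skeleton of a triangulation. This quotient is a finite simply connected complex. Let $B$ be its minimal model and $\Lambda V$ that of $M$, both complexified. The class $[N]$ gives a functional $\int:B^n\to\IC$ which vanishes on coboundaries.

The DGA morphisms $\varphi:\Lambda V^{\leq n}\to B$ form an affine algebraic variety $\mathscr V$, since $V^{\leq n}$ and each $B^i$ are finite dimensional. Represent $\omega$ by a cocycle in $\Lambda V^{\leq n}$, normalized to have value $1$ on $[M]$. The degree of every map $N\to M$ is a value of the regular function
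$$
\delta:\mathscr V\longrightarrow\IC,\qquad\delta(\varphi)=\int\varphi(\omega).
$$
A tangent vector at $\varphi$ is a $\varphi$-derivation $\vartheta:\Lambda V^{\leq n}\to B$ of degree zero which commutes with $d$. The derivative of $\delta$ in this direction is $\int\vartheta(\omega)$. Define
$$
\hat\vartheta:\Lambda V^{\leq n}\otimes\overline{V^{\leq n}}\longrightarrow B,\qquad\hat\vartheta(b\,\bar v)=(-1)^{|b|}\varphi(b)\vartheta(v).
$$
The Leibniz rule gives $\hat\vartheta s=\vartheta$, and then $ds+sd=0$ gives $\hat\vartheta d=-d\hat\vartheta$.

By iii) we have $s\omega=d\eta$ in the model of $LM$. As $d$ preserves the number of barred factors, we may take $\eta$ to be linear in $\bar V$. It has degree $n-2$, so it lies in the domain of $\hat\vartheta$. Hence
$$
\vartheta(\omega)=\hat\vartheta(d\eta)=-d\hat\vartheta(\eta)
$$
is exact, and the derivative of $\delta$ vanishes on every tangent space. So $\delta$ is constant on each of the finitely many irreducible components of $\mathscr V$.
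\end{proof}

It remains to find a nonzero class killed by $P$. Fix an odd integer $k\geq7$, and consider the minimal Sullivan algebra
$$
B=\Lambda(a,b,c,u,v,x,y),\qquad dc=ab,
$$
in which the other generators are closed and the degrees are
$$
\begin{array}{c|ccccccc}
\text{generator}&a&b&x&u&y&v&c\\\hline
\text{degree}&k&k+2&k+3&k+4&k+5&k+6&2k+1.
\end{array}
$$
Only $x$ and $y$ are even. A basis of $H^*(B)$ is given by the monomials in $x,y,u,v$, each multiplied by one of $1,a,b,ac,bc,abc$. Let $f\in B^n$ be the sum of all these basis elements of degree $n$.

\begin{Lemma}\label{noeuler} For large $n$, no derivation $\vartheta$ of $B$ of degree zero satisfies $[d,\vartheta]=0$ and $\vartheta[f]=[f]$.
\end{Lemma}

\begin{proof} The generators have distinct degrees, and nonzero decomposable elements have degree at least $2k+2$. So $\vartheta w=\lambda_ww$ for every generator $w$, with $\lambda_w\in\IQ$. The condition $[d,\vartheta]=0$ gives $\lambda_c=\lambda_a+\lambda_b$, and $\vartheta[f]=[f]$ says that every monomial of $f$ has eigenvalue $1$.

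The degrees of $x$ and $y$ have greatest common divisor $2$. For large $n$, each of the elements
$$
1,\ au,\ av,\ uv,\ bu,\ ac\quad(n\text{ even}),\qquad\quad a,\ b,\ u,\ v,\ auv,\ abc\quad(n\text{ odd})
$$
therefore occurs in $f$ multiplied by at least two different monomials in $x,y$. Comparing two of these gives $\lambda_x/|x|=\lambda_y/|y|=:\lambda$.

Put $e_w=\lambda_w-\lambda|w|$ and extend $e$ additively to monomials. Then $e_x=e_y=0$, and $e$ takes the value $1-\lambda n$ on each of the six listed elements. For either parity, these six equations imply
$$
1-\lambda n=0,\qquad e_a=e_b=e_c=e_u=e_v=0 .
$$
On the other hand, $\lambda_c=\lambda_a+\lambda_b$ and $|c|=|a|+|b|-1$ give $e_c=e_a+e_b+\lambda$. So $\lambda=0$, which contradicts $\lambda n=1$.
\end{proof}

\begin{Proposition}\label{crit} For every odd $k\geq7$ and all sufficiently large $n$, there are a $(k-1)$-connected CW complex $X$ of finite rational type and a class $\omega\in H^n(X)$ with $\omega\neq0$ and $P\omega=0$.
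\end{Proposition}

\begin{proof} Let $\mathscr D$ be the differential graded $B$-module of graded derivations of $B$. It is free on the partial derivatives $\partial_w$ with respect to the generators. Since $df=0$, the evaluation $\vartheta\mapsto\vartheta(f)$ is a $B$-linear chain map $\mathscr D\to B$ which raises degrees by $n$. Its mapping cone is $B\oplus\sigma\mathscr D$, where
$$
|\sigma\vartheta|=|\vartheta|+n-1,\qquad d(\sigma\vartheta)=\vartheta(f)-\sigma[d,\vartheta],\qquad \sigma(\beta\vartheta)=(-1)^{|\beta|}\beta\,\sigma\vartheta\quad(\beta\in B).
$$
Extend this differential as a derivation to the free algebra
$$
A:=B\otimes\Lambda(\sigma\partial_a,\dots,\sigma\partial_y).
$$
The seven new generators have degree at least $n-2k-2$. For large $n$, $A$ is a minimal Sullivan algebra generated in degrees $\geq k$. Let $X$ be its realization and let $\omega=[f]\in H^n(A)$.

For $n>4k+3$, a product of two new generators has degree larger than $n-1$. So every element of $A^{n-1}$ has the form $\beta+\sigma\vartheta$, with $\beta\in B^{n-1}$ and $\vartheta$ a derivation of degree zero. The equation $f=d(\beta+\sigma\vartheta)$ means that
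$$
[d,\vartheta]=0,\qquad\vartheta(f)=f-d\beta .
$$
This is excluded by Lemma \ref{noeuler}. Hence $\omega\neq0$.

Let $\bar W$ be the span of the barred generators of $B$. Then $A\otimes\bar W$ is a subcomplex of the model of $LX$, and it contains $sf$. Up to a shift of degrees, $B\otimes\bar W$ is the module of K\"ahler differentials of $B$, with universal derivation $s$. It is finitely generated and free, with dual $\mathscr D$. So there is an isomorphism of complexes, again up to a shift,
$$
A\otimes\bar W\cong\mathrm{Hom}_B(\mathscr D,A),
$$
under which $sf$ corresponds to the evaluation $\vartheta\mapsto\vartheta(f)$. By the definition of the differential of $A$, the map $\sigma:\mathscr D\to A$ is a $B$-linear null-homotopy of this evaluation. Thus $sf$ is exact, and $P\omega=0$.
\end{proof}

\begin{Theorem}\label{main2} a) A closed simply connected oriented manifold $M$ of dimension $n\geq2$ is strongly inflexible if and only if $P:H^n(M)\to H^{n-1}(LM)$ is zero.\\
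b) In every sufficiently large dimension there is a closed simply connected strongly inflexible manifold with $\Ric>0$.\\
c) For every $m$ and every sufficiently large dimension there is a closed $m$-connected stably parallelizable strongly inflexible manifold.
\end{Theorem}

\begin{proof} Part a) is contained in Proposition \ref{rigid}. Let $(X,\omega)$ be as in Proposition \ref{crit}. Suppose that $F:M\to X$ is a map from a closed simply connected $n$-manifold with $\langle F^*\omega,[M]\rangle\neq0$. Then $F^*\omega$ generates $H^n(M)$, and $PF^*\omega=0$ by naturality. So $M$ is strongly inflexible.

Theorem \ref{main} a) provides such an $M$ with $\Ric>0$, which proves b). For c), take $k>m$ and start with a stably framed manifold on which $\omega$ is nonzero. Framed surgery below the middle dimension makes it $m$-connected. As $X$ is $m$-connected, the map to $X$ extends over the traces of these surgeries.
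\end{proof}

A \emph{finite functorial semi-norm} in degree $n$ assigns to each space $Y$ a real-valued semi-norm on $H_n(Y;\IR)$, in such a way that continuous maps do not increase it. The deduction of the following corollary from Theorem \ref{main2} follows \cite{cl}.

\begin{Corollary} In every sufficiently large degree there is a finite functorial semi-norm which is nonzero on the fundamental class of a closed simply connected manifold with $\Ric>0$.
\end{Corollary}

\begin{proof} Let $M$ be as in Theorem \ref{main2} b), and let $\omega\in H^n(M)$ have value $1$ on $[M]$. For $\alpha\in H_n(Y;\IR)$ set
$$
|\alpha|:=\sup\big\{|\langle F^*\omega,\alpha\rangle| : F:Y\to M\text{ continuous}\big\}.
$$
This is clearly a functorial semi-norm, and $|[M]|\geq1$. By Thom's theorem, $\alpha$ is a finite linear combination of images of fundamental classes of closed oriented manifolds. Each of these manifolds maps to $M$ with only finitely many degrees, so $|\alpha|<\infty$.
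\end{proof}

\end{document}
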